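\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\1}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\title{Spectral gap for the stochastic Ricci flow\\ without convexity of the Liouville action}
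\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed surface, the area-normalized Ricci flow converges exponentially fast, by theorems of Hamilton and Chow. Its stochastic version, introduced by Dubédat and Shen, is a measure-valued diffusion which is symmetric with respect to Liouville quantum gravity, and for which no rate of convergence seems to be known. We prove that the area-normalized stochastic flow has a spectral gap as soon as its invariant probability measure exists, that is, for every genus, every $\gamma\in(0,2)$ and all insertions satisfying the extended Seiberg bounds. This includes the torus and the unit-area quantum sphere. Under the usual Seiberg bounds, we also compute the gap of the unnormalized flow exactly. On the other hand, the log-Sobolev inequality always fails for the normalized flow. The inequalities are proven for log-correlated fields on closed manifolds of any dimension.
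\end{abstract}

\section{Introduction and main results}

\subsection{Motivation and difficulties}

Consider on a closed surface $\Sigma$ a Riemannian metric evolving according to
\begin{equation}\label{eq:SRF}
\partial_t g=-2\,\mathrm{Ric}_g-2\lambda g+2\sqrt\pi\,\gamma\,\xi_g\, g\,,
\end{equation}
where $\xi_g$ is a space-time white noise with respect to $g$ itself. When $\gamma=0$ and $\lambda$ is chosen to preserve the area, this is the normalized Ricci flow, which converges exponentially fast to a metric of constant curvature \cite{Hamilton,Chow}. For $\gamma\in(0,2)$, it is the stochastic Ricci flow of Dubédat and Shen \cite{DS}. The equation is then formal. Its meaning is given by a Dirichlet form for the area measure $A$ of $g$, namely
\begin{equation}\label{eq:DSform}
2\pi\gamma^2\int\Big(\int_\Sigma\Big|\frac{\delta F}{\delta A}(x)\Big|^2A(\dd x)\Big)\nu(\dd A)\,,
\end{equation}
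where $\nu$ is the law of the area in Liouville conformal field theory \cite{DKRV,DRV,GRV} with cosmological constant $\mu=\lambda/(\pi\gamma^2)$. Restricting \eqref{eq:DSform} to measures of unit mass gives the area-normalized flow. Its equilibrium is the unit-area Liouville measure, which is the one expected to describe large random planar maps \cite{DKRV}.

Our aim is to decide whether the exponential convergence survives the addition of noise. For a reversible process, in the $L^2$ sense, this means proving a Poincaré inequality for \eqref{eq:DSform}.

In \cite{DS} the flow is constructed on the flat torus, the changes required by other surfaces and by insertions (conical singularities) are described, and the total area is identified as a one-dimensional diffusion whose long-time behavior is explicit. The construction is extended to $Q$-curvature flows in even dimensions in \cite{Piazza}. A different dynamics for the same measures, with a noise which is white for a fixed reference metric, is constructed in \cite{Garban,ORTW}. To our knowledge, beyond the total area, no rate of convergence for \eqref{eq:SRF} has been obtained, for any surface or any $\gamma>0$.

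The difficulty depends on the sign of
\begin{equation}\label{eq:s}
s=\frac1\gamma\Big(\sum_i\alpha_i-Q\chi\Big)\,,\qquad Q=\frac2\gamma+\frac\gamma2\,,
\end{equation}
where $\chi$ is the Euler characteristic and the $\alpha_i$ are the weights of the insertions. The unit-area measure is a Gaussian free field weighted by $(\int_\Sigma e^{\gamma X})^{-s}$. For $s>0$ (the Seiberg bound, corresponding to negative curvature) this weight is log-concave, and we will see that the Brascamp--Lieb inequality is enough. For $s=0$ (the torus) this argument gives nothing. For $s<0$ the weight is log-convex and unbounded. It favors configurations in which most of the area sits in a bubble of very small conformal diameter, and one has to show that the dynamics leaves such configurations at a uniform rate. We do so by proving that, at large depth, either the bubble can deflate at once or its scale drifts back on average. The drift is governed by the sign of an explicit cumulant, which turns out to be negative on the whole relevant range.

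\medskip

The results are the following.
\begin{enumerate}
\item The unit-area measure satisfies a Poincaré inequality whenever it exists (Theorem~\ref{thm:main}). Hence the normalized flow converges exponentially fast on every closed surface (Corollary~\ref{cor:flow}).
\item For $s>0$, the gap of \eqref{eq:SRF} is exactly $2\lambda$, and the gap of the normalized flow has an explicit lower bound (Theorem~\ref{thm:convex}).
\item For the normalized flow, no log-Sobolev inequality holds, even with a defect (Proposition~\ref{prop:noLSI}).
\end{enumerate}

Sections~\ref{sec:settings} and~\ref{sec:negative} contain the precise statements. Section~\ref{sec:criterion} reduces the problem to the gap of a Markov chain on $\Sigma^k$, and Section~\ref{sec:examples} gives the consequences for the flows. The convex case and the reduction are proven in Section~\ref{sec:convex}. The analysis of the chain, which is the main part of the work, is in Section~\ref{sec:chain}. Some remaining questions are listed in Section~\ref{sec:conclusion}.

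\subsection{Settings and main results}\label{sec:settings}

Let $\Sigma$ be a closed connected Riemannian manifold of dimension $d$. We write $|x-y|$ for the distance divided by the diameter, $B(x,r)$ for the corresponding closed balls and $\dd x$ for the volume, normalized to be a probability measure. For a measure $A$, we write $A(f)=\int f\dd A$ and $|A|=A(\Sigma)$. The notation $a\asymp b$ means that $a/b$ lies between two positive constants. The next conditions hold in the whole paper.

\begin{assumption}\label{ass}
The centered Gaussian field $X$ on $\Sigma$ has a covariance $G$ which is continuous off the diagonal and such that $G(x,y)+\ln|x-y|$ is bounded. We fix $0<\gamma<\sqrt{2d}$ and set $Q=d/\gamma+\gamma/2$. The insertions are distinct points $z_1,\dots,z_N$ with weights $\alpha_i<Q$, and $w$ is a measurable function with $w(x)\asymp\prod_i|x-z_i|^{-\gamma\alpha_i}$.
\end{assumption}

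Let $M_0=e^{\gamma X-\frac{\gamma^2}2\E X^2}\dd x$ be the Gaussian multiplicative chaos of $X$, and $M=wM_0$. We use the following standard facts \cite{Kahane,RV,Shamov,Berestycki}.
\begin{itemize}
\item[(G1)] Let $X=\sum_j\xi_je_j$ be the Karhunen--Loève expansion (the $e_j$ are continuous and the $\xi_j$ are independent standard Gaussian variables), and $X_n$ its partial sums. Then $\E[M_0\,|\,\xi_1,\dots,\xi_n]=e^{\gamma X_n-\frac{\gamma^2}2\E X_n^2}\dd x$, and this martingale converges to $M_0$.
\item[(G2)] (Girsanov) For measurable $\Phi\ge0$, $\E\int\Phi(M_0,x)M_0(\dd x)=\int\E\,\Phi(e^{\gamma^2G(x,\cdot)}M_0,x)\,\dd x$.
\item[(G3)] (Kahane) If two subcritical chaoses $M^1,M^2$ have the same base measure and their covariances satisfy $G_1\le G_2+C$, then $\E|M^1|^{-q}\le e^{C\gamma^2q(q+1)/2}\,\E|M^2|^{-q}$ for $q>0$. This extends to $\sigma$-finite base measures by exhaustion.
\item[(G4)] The chaos mass of a ball has all negative moments. For $0<q<2d/\gamma^2$, one has $\E M_0(B(x,r))^q\le C_q\,r^{\gamma Qq-\gamma^2q^2/2}$.
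\end{itemize}
Introduce
\begin{equation}\label{eq:psi}
\psi_\beta(q)=q\gamma(\beta-Q)+\frac{q^2\gamma^2}2\,,\qquad p_*=\min\Big(\frac{2d}{\gamma^2}\,,\ \min_i\frac{2(Q-\alpha_i)}\gamma\Big)\,.
\end{equation}
By (G4), for $0<q<2d/\gamma^2$, the $M$-mass of the annulus of radius $e^{-j}$ around $z_i$ has a $q$-th moment at most $Ce^{j\psi_{\alpha_i}(q)}$. Summing over $j$ shows that $\E|M|^{-s}<\infty$ when
\begin{equation}\label{eq:Seiberg}
s>-p_*\,.
\end{equation}
On surfaces, \eqref{eq:Seiberg} and $\alpha_i<Q$ are called the extended Seiberg bounds, and they are necessary and sufficient for $0<\E|M|^{-s}<\infty$, see \cite{DKRV,DOZZ}.

Under \eqref{eq:Seiberg}, the \emph{unit-volume Liouville measure} $\nu_s$ is the law of the probability measure $M/|M|$ under $|M|^{-s}\PP/\E|M|^{-s}$. For $s,\mu>0$, the \emph{Liouville measure} $\nu_{s,\mu}$ is the law of $VA$, where $A\sim\nu_s$ and $V$ is independent of $A$, with density proportional to $V^{s-1}e^{-\mu V}$ on $\R_+$.

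A \emph{cylinder function} is a function $F(A)=\varphi(A(f_1),\dots,A(f_n))$, where $\varphi$ and the $f_j$ are smooth, and $\varphi$ and $\nabla\varphi$ grow at most polynomially. Its derivative is the function on $\Sigma$ given by $DF=\sum_j\partial_j\varphi(A(f_1),\dots,A(f_n))f_j$. We set
\[
\cE_{s,\mu}(F)=\int A\big((DF)^2\big)\,\nu_{s,\mu}(\dd A)\,,\qquad \cE_s(F)=\int\Var_A(DF)\,\nu_s(\dd A)\,.
\]
Let $\gap_s$ be the infimum of $\cE_s(F)/\Var_{\nu_s}(F)$ over cylinder functions with non-zero variance, and define $\gap_{s,\mu}$ in the same way. Our main result is:

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, $\gap_s>0$ for every $s>-p_*$.
\end{theorem}

It follows from Proposition~\ref{prop:reduction} and Theorem~\ref{thm:chain} below. In the convex case, the constants are explicit and do not depend on $\Sigma$, $G$, $\gamma$ or $w$.

\begin{theorem}\label{thm:convex}
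Under Assumption~\ref{ass}, for all $s,\mu>0$,
\[\gap_{s,\mu}=\mu\qquad\text{and}\qquad\gap_s\ge s\,.\]
\end{theorem}

The proof, in Section~\ref{sec:proofconvex}, is a short application of the Brascamp--Lieb inequality. Related weighted Poincaré inequalities on the orthant can be found in \cite{KM}.

\subsection{A negative result}\label{sec:negative}

Theorem~\ref{thm:main} cannot be improved to hypercontractivity, even in the convex case.

\begin{proposition}\label{prop:noLSI}
Under Assumption~\ref{ass}, for every $s>-p_*$ there are cylinder functions $F_n$ with
\[\nu_s(F_n^2)=1\,,\qquad\sup_n\cE_s(F_n)<\infty\,,\qquad\nu_s(|F_n|)\longrightarrow0\,.\]
In particular, there is no constant $C$ such that $\mathrm{Ent}_{\nu_s}(F^2)\le C\cE_s(F)+C\nu_s(F^2)$ for all cylinder functions $F$.
\end{proposition}

The proof is in Section~\ref{sec:proofnoLSI}. The same dichotomy (a gap, but no log-Sobolev inequality) is known for the Fleming--Viot process with infinitely many types \cite{Stannat}, whose form is $\cE_s$ with $\nu_s$ replaced by the law of a Dirichlet process.

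\section{A criterion for the spectral gap}\label{sec:criterion}

Sampling a point from a chaos measure creates an insertion of weight $\gamma$, by (G2), and this raises $s$ by one. Thus $\nu_s$ is a finite-dimensional mixture of measures to which Theorem~\ref{thm:convex} applies.

More precisely, fix $s>-p_*$ and an integer $k\ge1$ with $s+k>0$, and write
\[p=-s\,,\qquad\sigma=s+k\,.\]
Let $A\sim\nu_s$ and, given $A$, let $x,y\in\Sigma^k$ be independent with law $A^{\otimes k}$. Denote by $\pi$ the law of $x$ and by $K(x,\cdot)$ the law of $y$ given $x$. We call $K$ the \emph{resampling chain}. It is reversible with respect to $\pi$, and its gap is
\[\kappa_k=\inf\Big\{\frac{\E(f(x)-f(y))^2}{2\Var_\pi(f)}\ :\ f\in L^2(\pi)\text{ non-constant}\Big\}\,.\]

\begin{proposition}\label{prop:reduction}
One has $\gap_s\ge(s+k)\,\kappa_k$.
\end{proposition}

This is proven in Section~\ref{sec:proofreduction}. Decomposing a non-convex measure into a mixture of simpler ones is a classical method, see for instance \cite{BB}, and the link between the gap of a two-block Gibbs sampler and a maximal correlation is in \cite{LWK}. The real issue is the following.

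\begin{theorem}\label{thm:chain}
If $s>-p_*$, $k\ge2$ and $s+k>0$, then $\kappa_k>0$.
\end{theorem}

The proof occupies Sections~\ref{sec:tree} to~\ref{sec:proofchain}.

\begin{remark}\label{rem:cumulant}
The condition $p<p_*$ enters through the cumulant $\psi_\beta$ of \eqref{eq:psi}. A bubble which cannot deflate exists only if $p\ge(Q-\beta)/\gamma$, where $\beta=\alpha_i$ if it sits at $z_i$ and $\beta=0$ otherwise. Dividing its diameter by $e^n$ multiplies its weight by at most $Ce^{n\psi_\beta(p)}$. Away from the insertions, the number of available positions is also multiplied by $e^{dn}$. Now
\begin{equation}\label{eq:signs}
\psi_0(p)+d=\frac{\gamma^2}2(p-1)\Big(p-\frac{2d}{\gamma^2}\Big)\,,\qquad\psi_{\alpha_i}(p)=\frac{\gamma^2}2\,p\Big(p-\frac{2(Q-\alpha_i)}\gamma\Big)\,.
\end{equation}
Since $Q>\gamma$ and $Q>\alpha_i$, the first quantity is negative for $Q/\gamma\le p<p_*$, and the second one is negative for $(Q-\alpha_i)/\gamma\le p<p_*$.
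\end{remark}

\section{Examples}\label{sec:examples}

\subsection{The stochastic Ricci flow}\label{sec:SRF}

Let $d=2$ and let $X$ be the zero-mean Gaussian free field, whose Cameron--Martin product is $\langle h,h\rangle_\nabla=\frac1{2\pi}\int|\nabla h|^2\dd\mathrm{vol}$. By \cite{DKRV,DRV,GRV}, the law of the area in Liouville theory is $\nu_{s,\mu}$ (if $s>0$), and its unit-area version is $\nu_s$. Here $s$ is given by \eqref{eq:s}, and $w$ is $\exp(\gamma\sum_i\alpha_iG(z_i,\cdot))$ times a smooth positive function.

The forms are closable by the integration by parts argument of \cite{DS}, which we recall. For smooth $h$ with mean $\bar h$, shifting $X$ in the direction $(h-\bar h)/\gamma$ gives
\[\int\Cov_A(DF,h)\,\nu_s(\dd A)=\E_s[F\,\Theta_h]\,,\qquad\Theta_h=\gamma^{-1}\langle X,h\rangle_\nabla+s\big(A(h)-\bar h\big)\,,\]
where $\E_s$ is the expectation weighted by $|M|^{-s}$. Since \eqref{eq:Seiberg} is an open condition, $\Theta_h$ has all its moments by Hölder's inequality. Suppose that $F_n\to0$ in $L^2(\nu_s)$ and that $DF_n-A(DF_n)\to\zeta$ in $L^2(\nu_s(\dd A)A(\dd x))$. The formula applied to $F_n\Phi$, with $\Phi$ a cylinder function, gives $\int\Phi\,A(\zeta h)\,\dd\nu_s=0$ for all $\Phi$ and $h$, so that $\zeta=0$. The argument for $\cE_{s,\mu}$ is the same, with $\Theta_h=\gamma^{-1}\langle X,h\rangle_\nabla+\mu A(h)-s\bar h$.

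Let $(P_t^{s,\mu})$ and $(P_t^s)$ be the Markov semi-groups of the closures of $2\pi\gamma^2\cE_{s,\mu}$ and $2\pi\gamma^2\cE_s$. The first one is the flow \eqref{eq:SRF}, with insertions. (For $s<1$ the total area reaches zero, and our choice of domain does not kill the process there.) The second one is the \emph{area-normalized stochastic Ricci flow}. To explain this name, take no insertion and a reference metric of unit area and constant curvature, and set $\phi=\gamma X/2$. The expression of $\Theta_h$ then corresponds to the equation
\[\dd A_t(h)=\Big(2\int\phi_t\Delta h+\pi(4+\gamma^2)\chi\,\big(A_t(h)-\bar h\big)\Big)\dd t+2\sqrt\pi\,\gamma\sqrt{\Var_{A_t}(h)}\,\dd B^h_t\,,\]
which for $\gamma=0$ and $A=e^{2\phi}\dd x$ is the normalized Ricci flow. By the spectral theorem, our results give:

\begin{corollary}\label{cor:flow}
Consider any closed connected surface, any $\gamma\in(0,2)$ and any insertions satisfying the extended Seiberg bounds. There is $r>0$ such that
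\[\forall F\in L^2(\nu_s),\ \forall t\ge0,\qquad\|P^s_tF-\nu_s(F)\|_{L^2(\nu_s)}\le e^{-rt}\|F-\nu_s(F)\|_{L^2(\nu_s)}\,.\]
If $s>0$, one can take $r=2\pi\gamma^2s$. In that case the same inequality holds for $P_t^{s,\mu}$ in $L^2(\nu_{s,\mu})$, and the best rate is $2\pi\gamma^2\mu=2\lambda$.
\end{corollary}

\subsection{Hyperbolic surfaces, the torus and the sphere}

\emph{Negative Euler characteristic.} Without insertion, $s=Q|\chi|/\gamma>0$ and we get $r=\pi(4+\gamma^2)|\chi|$, uniformly in the conformal structure. As $\gamma\to0$ this tends to $4\pi|\chi|$, the absolute value of the mean scalar curvature, which is the rate in Hamilton's estimates \cite{Hamilton}.

\emph{The flat torus.} Without insertion, $s=0$ and $w$ is constant. The unnormalized flow is absorbed at zero area in finite time \cite{DS}, but the normalized one has a gap. Let $\rho$ be the supremum of $\E|A(e)|^2$ over the non-trivial characters $e$ of the torus. Then
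\[1-\rho\le\gap_0\le(1-\rho)/\rho\,.\]
Indeed, for $k=1$ the chain $K$ is a convolution with eigenvalues $\E|A(e)|^2$, so $\kappa_1=1-\rho$. The upper bound is obtained by testing the real and imaginary parts of $A(e)$.

\emph{The sphere.} Without insertion there is no unit-area Liouville probability measure, because the Möbius group is not compact. The unit-area quantum sphere is obtained by marking three points of weight $\gamma$ \cite{DKRV,AHS}. Then $s=2-4/\gamma^2$ and $p_*=4/\gamma^2-1$, so Corollary~\ref{cor:flow} applies for every $\gamma\in(0,2)$. Convexity only covers $\gamma>\sqrt2$. For pure gravity, $\gamma^2=8/3$, it gives $\gap_s\ge1/2$.

\subsection{Higher dimensions}

On the admissible even-dimensional manifolds of \cite{DHKS}, the co-polyharmonic Gaussian field satisfies Assumption~\ref{ass}, and its Cameron--Martin space contains the smooth functions of zero mean. Section~\ref{sec:SRF} thus applies to the Polyakov--Liouville measures of that work, whose stochastic quantization is a $Q$-curvature flow \cite{Piazza}.

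\section{On the convex case}\label{sec:convex}

\subsection{Proof of Theorem~\ref{thm:convex}}\label{sec:proofconvex}

The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that, for a probability density proportional to $e^{-U}$ on $\R^n$ with $U$ of class $\cC^2$ and $\nabla^2U>0$, the variance of a $\cC^1$ square-integrable function $F$ is at most the mean of $\nabla F\cdot(\nabla^2U)^{-1}\nabla F$.

Assume first that $w$ is bounded, and replace $M$ by $M_n=\E[M\,|\,\xi_1,\dots,\xi_n]$. Then $\nu_s$ becomes the law of $A=M_n/|M_n|$ when $\xi\in\R^n$ has the potential $U=|\xi|^2/2+s\ln|M_n|$. For $a\in\R^n$, set $h_a=\gamma\sum_ja_je_j$. Then
\[a\cdot\nabla^2U\,a=|a|^2+s\Var_A(h_a)\,,\qquad a\cdot\nabla_\xi F(A)=\Cov_A(DF,h_a)\,.\]
By the Cauchy--Schwarz inequality,
\[\nabla_\xi F\cdot(\nabla^2U)^{-1}\nabla_\xi F=\sup_{a\ne0}\frac{(a\cdot\nabla_\xi F)^2}{a\cdot\nabla^2U\,a}\le\frac1s\Var_A(DF)\,,\]
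which gives $s\Var(F)\le\cE_s(F)$ for the approximation.

Similarly, by the change of variable $V=e^c|M_n|$, the measure $\nu_{s,\mu}$ becomes the law of $A=e^cM_n$ when $(c,\xi)\in\R^{1+n}$ has the potential $U=|\xi|^2/2-sc+\mu|A|$. In the direction $(a_0,a)$, the Hessian of $U$ is $|a|^2+\mu A((a_0+h_a)^2)$ and the derivative of $F$ is $A((a_0+h_a)DF)$. The same argument gives $\mu\Var(F)\le\cE_{s,\mu}(F)$.

After integrating in $V$, all the terms in these inequalities are of the form $\E[|M_n|^{-s}\Phi(M_n/|M_n|)]/\E|M_n|^{-s}$, with $\Phi$ bounded and weakly continuous. Since $\E|M_n|^{-2s}\le\E|M|^{-2s}<\infty$ by Jensen's inequality, we may let $n\to\infty$. For a general $w$, we apply the result to $\min(w,j)$ and let $j\to\infty$ by dominated convergence.

Finally, $F(A)=|A|$ has variance $s/\mu^2$ under $\nu_{s,\mu}$ and $\cE_{s,\mu}(F)=s/\mu$. Hence $\gap_{s,\mu}=\mu$.\qed

\subsection{Proof of Proposition~\ref{prop:reduction}}\label{sec:proofreduction}

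For a finite sequence $x$ of distinct points, write
\[M_x=\prod_ae^{\gamma^2G(x_a,\cdot)}M\,,\qquad W(x)=\prod_aw(x_a)\prod_{a<b}e^{\gamma^2G(x_a,x_b)}\,.\]
Applying (G2) $k$ times gives, for $\Phi\ge0$,
\[\E\int\Phi(M,x)|M|^{-s-k}M^{\otimes k}(\dd x)=\int W(x)\,\E\big[\Phi(M_x,x)|M_x|^{-\sigma}\big]\dd x\,.\]
With the same formula for $2k$ points, we see that $\pi$ and $K$ have the densities
\begin{equation}\label{eq:densities}
\pi(x)=\frac{W(x)\,\E|M_x|^{-\sigma}}{\E|M|^{-s}}\,,\qquad K(x,y)=\frac{W(x,y)\,\E|M_{x,y}|^{-\sigma-k}}{W(x)\,\E|M_x|^{-\sigma}}\,.
\end{equation}
Moreover, the law of $A$ given $x$ is the unit-volume measure with parameter $\sigma>0$ and $k$ more insertions of weight $\gamma<Q$. Applying Theorem~\ref{thm:convex} to it and integrating in $x$, we get
\[\E\Var(F\,|\,x)\le\cE_s(F)/\sigma\,.\]
Let $\nu_s(F)=0$, set $f(x)=\E[F\,|\,x]$, and denote $L^2$ norms by $\|\cdot\|$. Since $x$ and $y$ are independent given $A$, we have $\frac12\E(f(x)-f(y))^2=\|f\|^2-\|\E[f(x)|A]\|^2$. Therefore
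\[\|f\|^2=\E\big[F\,\E[f(x)|A]\big]\le\sqrt{1-\kappa_k}\,\|F\|\,\|f\|\,,\]
and $\E\Var(F\,|\,x)=\|F\|^2-\|f\|^2\ge\kappa_k\|F\|^2$.\qed

\section{On the resampling chain}\label{sec:chain}

We first describe the proof of Theorem~\ref{thm:chain} informally.
\begin{itemize}
\item \emph{Reduction to a tree.} The gap of $K$ only depends on the densities \eqref{eq:densities} up to constants. At this precision, the chaos can be replaced by a Gaussian walk indexed by the tree of scales of the marked points.
\item \emph{Where the mass is.} In the tree model, log-concavity forces the mass to stay close to the root and the branching vertices. As a consequence, from any state, the chain jumps with a probability bounded below to a cluster of points whose mutual distances are comparable.
\item \emph{Leaving a deep cluster.} Either some mass remains at a higher vertex, and the chain can jump there, or the cluster carries almost all the mass. In the second case the chain can move $n$ scales upwards, where $\pi$ is exponentially larger by Remark~\ref{rem:cumulant}.
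\end{itemize}

In this section $k\ge2$, $\sigma=s+k>0$ and $Z=\{z_1,\dots,z_N\}$. We assume that $N\ge1$, since adding an insertion of weight $0$ changes neither $\nu_s$ nor $p_*$. The constants $c,C>0$, and those implicit in $\asymp$ and $O(1)$, may depend on the data of Assumption~\ref{ass}, on $s$ and on $k$. They never depend on the sampled points, nor on the integer $n$ of Sections~\ref{sec:alternative} and~\ref{sec:proofchain}.

\subsection{Comparison with a tree}\label{sec:tree}

Let $S$ consist of $Z$ and at most $2k$ other points. A point $u\in S$ has a weight $\alpha_u$, equal to $\alpha_i$ if $u=z_i$ and to $\gamma$ otherwise. Set $w_S=\prod_{u\in S}|\cdot-u|^{-\gamma\alpha_u}$ and $M_S=w_SM_0$.

A \emph{tree} $T$ on $S$ is given by a symmetric function $\tau$ with $\tau(u,u')\in\N=\{0,1,\dots\}$ for $u\neq u'$, $\tau(u,u)=\infty$ and $\tau(u,u'')\ge\min(\tau(u,u'),\tau(u',u''))$. Its vertices are the pairs $(u,t)\in S\times\N$, where $(u,t)$ and $(u',t)$ are identified if $t\le\tau(u,u')$. The vertex $v=(u,t)$ has level $|v|=t$, parent $(u,t-1)$ if $t\ge1$, and weight $\alpha(v)=\sum_{u':\tau(u,u')\ge t}\alpha_{u'}$. The root is the only vertex of level $0$, and each level has at most $|S|$ vertices. We write $v\wedge v'$ for the last common ancestor and $\ell(v,v')$ for the graph distance.

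The tree is \emph{$R$-adapted} if $|\tau(u,u')+\ln|u-u'||\le R$ for all $u\ne u'$. Such a tree always exists with $R=1+\ln|S|$: let $\tau(u,u')$ be the largest $t$ such that $u$ and $u'$ are joined by a chain in $S$ with steps of length at most $e^{-t}$.

For $v$ different from the root, let the $\eta_v$ be independent Gaussian variables with mean $\alpha(v)-Q$ and variance $1$. Let $H_v$ be the sum of the $\eta$'s along the path from the root to $v$, and
\[Y=\sum_{v\in T}e^{\gamma H_v}\,.\]
Then $Y\ge1$. Moreover $Y<\infty$ almost surely, since the drift along the ray of $u$ is eventually $\alpha_u-Q<0$.

\begin{lemma}\label{lem:tree}
For $q,R>0$ and any $R$-adapted tree on $S$, one has $\E|M_S|^{-q}\asymp\E Y^{-q}$, with constants depending on $q$ and $R$ but not on $S$ or on the tree.
\end{lemma}

Negative moments with merging insertions are studied through the radial part of the field in \cite{KRV,Oikarinen,BW}, and \cite{BW} gives exact asymptotics when two points merge. Lemma~\ref{lem:tree} is less precise, but it is uniform over all merging patterns.

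\begin{proof}
Say that $y\in\Sigma$ is \emph{attached} to $v=(u,t)$ if $|y-u|\le Ce^{-t}$ and $\dist(y,S)\ge ce^{-t}$. In that case, the triangle inequality gives
\begin{equation}\label{eq:attached}
\forall u'\in S,\qquad|y-u'|\asymp\max(e^{-t},|u-u'|)\asymp e^{-\min(t,\tau(u,u'))}\,.
\end{equation}
Since $\E H_v=\sum_{u'}\alpha_{u'}\min(t,\tau(u,u'))-Qt$ and $\gamma Q=d+\gamma^2/2$, it follows that
\begin{equation}\label{eq:weight}
w_S(y)\,e^{-dt-\gamma^2t/2}\asymp e^{\gamma\E H_v}\,.
\end{equation}
If moreover $y'$ is attached to $v'=(u',t')$, then $\Cov(H_v,H_{v'})=|v\wedge v'|=\min(t,t',\tau(u,u'))$, so that
\begin{equation}\label{eq:cov}
e^{-\Cov(H_v,H_{v'})}\asymp\max(e^{-t},e^{-t'},|y-y'|)\,.
\end{equation}

\emph{Lower bound.} Each $y\notin S$ is attached to $v(y)=(u,\lfloor-\ln|y-u|\rfloor)$, where $u$ is a closest point of $S$. By \eqref{eq:cov}, the field $y\mapsto H_{v(y)}-\E H_{v(y)}$ has a covariance at most $G+C$. The set $\{y:v(y)=v\}$ has volume at most $Ce^{-d|v|}$. Hence, by \eqref{eq:weight}, the chaos of this field with base measure $w_S\dd y$ has mass at most $CY$. By (G3), $\E|M_S|^{-q}\ge c\,\E Y^{-q}$.

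\emph{Upper bound.} Enumerate the vertices by increasing level. For each $v=(u,t)$ in turn, pick $y_v\in B(u,e^{-t})$ with $\dist(y_v,S)\ge c_1e^{-t}$ and $|y_v-y_{v'}|\ge c_2e^{-|v'|}$ for every earlier $v'$. If $c_2\le c_1/2$, the last condition is automatic when $e^{-t}\le c_1e^{-|v'|}/2$. The number of the other earlier vertices is bounded in terms of $c_1$, and each of them excludes a ball of radius at most $2c_2e^{-t}/c_1$. Comparing volumes, the choice is possible if $c_1$, and then $c_2$, are small enough.

The points of $D_v=B(y_v,c_2e^{-|v|}/4)$ are attached to $v$, and $\dist(D_v,D_{v'})\ge c\max(e^{-|v|},e^{-|v'|})$ for $v\ne v'$. By \eqref{eq:cov}, for $y\in D_v$ and $y'\in D_{v'}$,
\[G(y,y')\le\Cov(H_v,H_{v'})+\1_{v=v'}\ln\frac{e^{-|v|}}{|y-y'|}+C\,.\]
Fix a Gaussian field on the Euclidean unit ball with covariance $-\ln|a-a'|+O(1)$. Transport independent copies of it to the balls $D_v$ by the rescaled exponential maps, whose distortion is bounded if $c_2$ is small. Up to $O(1)$, the right hand side above is the covariance of the sum of these copies and of $H_v-\E H_v$. Thus (G3) on $\bigcup_vD_v$, together with \eqref{eq:weight}, gives
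\[\E|M_S|^{-q}\le C\,\E\Big(\sum_ve^{\gamma H_v}\zeta_v\Big)^{-q}\,,\]
where the $\zeta_v$ are copies of the chaos mass of the unit ball, independent of $H$. By Jensen's inequality, $(\sum_ve^{\gamma H_v}\zeta_v)^{-q}\le Y^{-q-1}\sum_ve^{\gamma H_v}\zeta_v^{-q}$. We conclude with (G4).
\end{proof}

\subsection{Localization of the mass}

Let $T$ be a tree on $S$. Set $\cN(T)=\E Y^{-\sigma}$, write $\E_T$ for the expectation under $Y^{-\sigma}\PP/\cN(T)$, and let
\[a_v=e^{\gamma H_v}/Y\,,\qquad m(v)=\E_Ta_v\,.\]
Then $m$ is a probability measure on the vertices. Let $T_v$ be the set of the descendants of $v$, including $v$.

\begin{lemma}\label{lem:gauss}
For $v$ different from the root,
\begin{equation}\label{eq:slope}
\E_T\eta_v=\alpha(v)-Q-\gamma\sigma\,m(T_v)\,.
\end{equation}
For two vertices $v,v'$, write $\xi=H_v-H_{v'}$ and $\ell=\ell(v,v')$. Then, for all $b\in\R$ and $\theta>0$,
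\begin{gather}
\E_Te^{b(\xi-\E_T\xi)}\le e^{b^2\ell/2}\,,\label{eq:subg}\\
m(v)^2\le e^{C\ell}m(v')\,,\label{eq:harnack}\\
\E_T\xi\le-\theta\ell\quad\Longrightarrow\quad m(v)\le e^{-\theta\min(\theta,\gamma)\ell/2}\,.\label{eq:decay}
\end{gather}
\end{lemma}

\begin{proof}
Since $\partial\ln Y/\partial\eta_v=\gamma\sum_{v'\in T_v}a_{v'}$, \eqref{eq:slope} is a Gaussian integration by parts.

Write $\xi=\epsilon\cdot\eta$, where $\epsilon$ has $\ell$ entries equal to $\pm1$ and the others equal to $0$. By the Cameron--Martin formula,
\[\E[e^{b\xi}Y^{-\sigma}]=e^{b\E\xi+b^2\ell/2}\,\E[Y(\eta+b\epsilon)^{-\sigma}]\,.\]
As $\ln Y$ is convex in $\eta$, the last factor is log-concave in $b$. Indeed, marginals of log-concave functions are log-concave \cite{Prekopa}; we apply this to the tree cut at a finite level and pass to the limit by dominated convergence. Thus $b\mapsto\ln\E_Te^{b\xi}-b^2\ell/2$ is concave. It lies below its tangent at $0$, which is \eqref{eq:subg}.

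By \eqref{eq:slope}, $|\E_T\xi|\le C\ell$. The Cauchy--Schwarz inequality and $a_v\le1$ give $m(v)^2\le m(v')\E_T[a_v^2/a_{v'}]\le m(v')\E_Te^{\gamma\xi}$, whence \eqref{eq:harnack}. Finally, $a_v\le\min(1,e^{\gamma\xi})\le e^{b\xi}$ for $b=\min(\theta,\gamma)$, so \eqref{eq:decay} follows from \eqref{eq:subg}.
\end{proof}

Call \emph{nodes} the root and the vertices with at least two children. There are at most $|S|$ of them.

\begin{lemma}\label{lem:nodes}
For every $\delta>0$ there is $R_\delta\in\N$ such that, for every tree, the vertices at distance more than $R_\delta$ from all the nodes have total $m$-mass at most $\delta$.
\end{lemma}

\begin{proof}
The vertices which are not nodes form at most $2|S|$ paths. Consider one of them, $v_1,\dots,v_{L-1}$, going down from a node $v_0$ to a node $v_L$, with possibly $L=\infty$. The weight $\alpha(v_j)$ is the same for all $j\ge1$. By \eqref{eq:slope}, the slopes $b_j=\E_T\eta_{v_j}$ satisfy
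\[b_{j+1}-b_j=\gamma\sigma\,m(v_j)\ge0\,,\qquad1\le j<L\,.\]
Fix $\theta\in(0,\gamma)$.
\begin{itemize}
\item If $b_j\le-\theta$, then $\E_T(H_{v_j}-H_{v_0})\le-\theta j$, so $m(v_j)\le e^{-\theta^2j/2}$ by \eqref{eq:decay}.
\item If $b_{j+1}\ge\theta$, then $L<\infty$, because an infinite path has weight $\alpha_u<Q$ for a single point $u$ and hence negative slopes. Then $\E_T(H_{v_j}-H_{v_L})\le-\theta(L-j)$, so $m(v_j)\le e^{-\theta^2(L-j)/2}$.
\item The remaining indices form an interval. By telescoping, their total mass is at most $2\theta/(\gamma\sigma)$.
\end{itemize}
It remains to take $\theta$ small, and then $R_\delta$ large.
\end{proof}

\subsection{Clusters and transitions}

Given $\varepsilon>0$, let $\cC_t$ ($t\in\N$) be the set of the $y\in\Sigma^k$ such that, for all $a\ne b$,
\[e^{-t-1}<|y_1-y_2|\le e^{-t}\,,\qquad\varepsilon e^{-t}\le|y_a-y_b|\le2e^{-t}\,,\qquad\dist(y_a,Z)\ge\varepsilon e^{-t}\,.\]
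These sets are disjoint. The \emph{clusters} and the \emph{pinned clusters} are the elements of
\[\cC=\bigcup_t\cC_t\qquad\text{and}\qquad\cP=\bigcup_{i,t}\cP_{i,t}\,,\quad\text{where}\quad\cP_{i,t}=\cC_t\cap B(z_i,e^{-t})^k\,.\]
Let $x\in\Sigma^k$ have distinct coordinates outside $Z$, and let $S=Z\cup x$. For $u\in S$ and $t\in\N$, set
\[\cU_x(u,t)=\{y\in\cC_t\cap B(u,e^{-t})^k\ :\ \dist(y_a,S)\ge\varepsilon e^{-t}\text{ for all }a\}\,.\]
There is a point $u'\in\Sigma$ with $|u-u'|=e^{-t}/2$. The $y\in B(u,e^{-t})^k$ with $y_1\in B(u,e^{-t}/20)$ and $y_2\in B(u',e^{-t}/20)$ have volume at least $ce^{-dkt}$, and the conditions involving $\varepsilon$ remove a volume at most $C\varepsilon^de^{-dkt}$. We can thus fix $\varepsilon$ once and for all so that
\begin{equation}\label{eq:volume}
\mathrm{vol}\,\cU_x(u,t)\ge ce^{-dkt}\,,\qquad\mathrm{vol}\,\cU_x(u,0)\ge\tfrac34\,\mathrm{vol}\,\cC_0\,.
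\end{equation}
From now on, ``adapted'' means $R$-adapted with $R=O(1)$.

\begin{lemma}\label{lem:kernel}
Let $T$ be an adapted tree on $Z\cup x$ and let $v=(u,t)$ be a vertex. Then
\[\forall y\in\cU_x(u,t),\qquad K(x,y)\ge c\,e^{dkt}\,m(v)^k\,.\]
\end{lemma}

\begin{proof}
Add to $T$ one ray starting from $v$ for each $y_a$. By \eqref{eq:attached}, this gives an adapted tree on $Z\cup x\cup y$. Let $Y'$ be its sum, and $\hat Y$ the part of $Y'$ which comes from the vertices of $T$. Then $\hat Y$ is the sum $Y$ with the drifts raised by $k\gamma$ between the root and $v$. Moreover $Y'\le\hat Y(1+\Xi)$, where $\Xi$ is the sum over the new rays, with heights measured from $v$. The variable $\Xi$ is finite, independent of $\hat Y$, and has a fixed law. Using the Cameron--Martin formula, we get
\[\E(Y')^{-\sigma-k}\ge c\,\E\hat Y^{-\sigma-k}=c\,\frac{\E[e^{k\gamma H_v}Y^{-\sigma-k}]}{\E e^{k\gamma H_v}}=c\,\frac{\cN(T)\,\E_Ta_v^k}{\E e^{k\gamma H_v}}\,.\]
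On the other hand, by \eqref{eq:weight},
\[\frac{W(x,y)}{W(x)}\asymp e^{k(k-1)\gamma^2t/2}\prod_aw_S(y_a)\asymp e^{dkt}e^{k\gamma\E H_v+k^2\gamma^2t/2}=e^{dkt}\,\E e^{k\gamma H_v}\,.\]
With \eqref{eq:densities} and Lemma~\ref{lem:tree}, this gives $K(x,y)\ge ce^{dkt}\E_Ta_v^k\ge ce^{dkt}m(v)^k$.
\end{proof}

For clusters we use particular trees. For integers $0\le h\le t$, let $T(i,h,t)$ be the tree on $Z\cup x$ with $\tau(x_a,x_b)=t$, $\tau(x_a,z_i)=h$, and $\tau=0$ for all other pairs of distinct points. Write $o_j=(x_1,j)$. The nodes are $o_0$, $o_h$ and $o_t$.

If $x\in\cC_t$, then $|x_a-z_j|\asymp|x_1-z_j|$ for all $a$ and $j$. Hence $T(i,h,t)$ is adapted if $z_i$ is an insertion closest to $x_1$ and $h=\min(t,\lfloor-\ln|x_1-z_i|\rfloor)$. If $x\in\cP_{i,t}$, then $T(i,t,t)$ is adapted. Whenever $T=T(i,h,t)$ is adapted to $Z\cup x$, \eqref{eq:densities} and Lemma~\ref{lem:tree} give
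\begin{equation}\label{eq:omega}
\pi(x)\asymp e^{dkt}\omega(T)\,,\qquad\text{where}\quad\omega(T)=e^{k\gamma\alpha_ih+t\psi_0(k)}\cN(T)\,.
\end{equation}

\subsection{An alternative for deep clusters}\label{sec:alternative}

We consider the last segment of the path $o_0,\dots,o_t$ in two situations.
\begin{itemize}
\item \emph{Free case:} $T=T(i,h,t)$. We set $L=t-h$, $\beta=0$ and $T^{(n)}=T(i,h,t-n)$.
\item \emph{Pinned case:} $T=T(i,t,t)$. We set $L=t$, $\beta=\alpha_i$ and $T^{(n)}=T(i,t-n,t-n)$.
\end{itemize}
In both cases, write $o=o_{t-L}$. The nodes are $o_0$, $o$ and $o_t$. The $L$ edges between $o$ and $o_t$ have drift $k\gamma+\beta-Q$, and for $n<L$ the tree $T^{(n)}$ is obtained by contracting $n$ of them.

\begin{lemma}\label{lem:alternative}
For every $n\ge1$ there is $\delta_n>0$ such that, in both cases, one of the following holds:
\begin{itemize}
\item[(a)] $\max(m(o_0),m(o))\ge\delta_n$;
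\item[(b)] $L>n$, $\ m(o_{t-n})\ge\delta_n$, $\ p\ge(Q-\beta)/\gamma\ $ and $\ \omega(T)\le2e^{n\psi_\beta(p)}\omega(T^{(n)})$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $n$. If the statement is false, there is a sequence of trees, the $j$-th of which satisfies neither (a) nor (b) with $\delta_n=1/j$. We may assume that $i$ and the case are the same along the sequence. All limits below are taken along it.

We have $m(o_0)+m(o)\to0$. By \eqref{eq:harnack}, the mass within any fixed distance of $o_0$ or $o$ also vanishes. Lemma~\ref{lem:nodes} then shows that, for every $\delta>0$, eventually
\begin{equation}\label{eq:tight}
m\{v:\ell(v,o_t)\le R_\delta\}\ge1-2\delta\,.
\end{equation}
With \eqref{eq:harnack}, this implies successively that $\liminf m(o_t)>0$, that $L\to\infty$, and that $\liminf m(o_{t-n})>0$.

By \eqref{eq:slope} and \eqref{eq:tight}, and since $k-\sigma=p$, eventually
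\[\E_T\eta_{o_j}\le p\gamma+\beta-Q+2\gamma\sigma\delta\qquad\text{for }t-L<j\le t-R_\delta\,.\]
The other slopes are bounded. If $p\gamma+\beta-Q$ were negative, taking $\delta$ small would give $\E_T(H_{o_t}-H_o)\le-\theta L$ eventually, for some $\theta>0$. Then $m(o_t)\to0$ by \eqref{eq:decay}, which is false. Hence $p\ge(Q-\beta)/\gamma$.

It remains to compare the weights. Let $o'=o_{t-L+n}$ and $\Delta=H_{o'}-H_o$, and set
\[Y_{\rm out}=\sum_{v\notin T_{o_{t-L+1}}}e^{\gamma H_v}\,,\qquad Y'=Y_{\rm out}+e^{-\gamma\Delta}\sum_{v\in T_{o'}\setminus\{o'\}}e^{\gamma H_v}\,.\]
Under $\PP$, the variable $Y'$ is independent of $\Delta$ and is distributed as the sum associated with $T^{(n)}$. Since $e^{\gamma\Delta}Y'\le Y+e^{\gamma\Delta}Y_{\rm out}$,
\[\cN(T^{(n)})\,\E e^{-\sigma\gamma\Delta}=\E(e^{\gamma\Delta}Y')^{-\sigma}\ge\cN(T)\,\E_T\big(1+e^{\gamma\Delta}Y_{\rm out}/Y\big)^{-\sigma}\,.\]
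The vertices in $Y_{\rm out}$ are at distance at least $L$ from $o_t$, so $\E_T[Y_{\rm out}/Y]\to0$ by \eqref{eq:tight}. Since $n$ is fixed, $\E_Te^{\gamma\Delta}$ is bounded by \eqref{eq:slope} and \eqref{eq:subg}. Thus the last expectation above tends to $1$, and eventually $\cN(T)\le2\cN(T^{(n)})\,\E e^{-\sigma\gamma\Delta}$. By \eqref{eq:omega},
\[\frac{\omega(T)}{\omega(T^{(n)})}\le2\exp\Big[n\Big(k\gamma(\beta-Q)+\frac{k^2\gamma^2}2-\sigma\gamma(k\gamma+\beta-Q)+\frac{\sigma^2\gamma^2}2\Big)\Big]=2e^{n\psi_\beta(p)}\,.\]
So (b) eventually holds, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chain}}\label{sec:proofchain}

Let $f\in L^2(\pi)$ and $\cD(x)=\int(f(x)-f(y))^2K(x,y)\dd y$. Subtracting a constant, we assume that $0$ is a median of $f$ for the uniform law on $\cC_0$. It is enough to prove that $\pi(f^2)\le C\pi(\cD)$.

We use the inequality $f(x)^2\le2(f(x)-f(y))^2+2f(y)^2$ in two ways. First, suppose that $K(x,E')\ge\delta$ for all $x\in E$. Integrating against $\pi(\dd x)K(x,\dd y)$ over $E\times E'$ and using the invariance of $\pi$, we get
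\begin{equation}\label{eq:jump}
\pi(f^2\1_E)\le\frac2\delta\big(\pi(\cD)+\pi(f^2\1_{E'})\big)\,.
\end{equation}
Second, suppose that the vertex $(u,t)$ has mass at least $\delta$ in an adapted tree on $Z\cup x$. Averaging over $y\in\cU_x(u,t)$ and using \eqref{eq:volume} and Lemma~\ref{lem:kernel}, we get
\begin{equation}\label{eq:climb}
f(x)^2\le C\delta^{-k}\cD(x)+Ce^{dkt}\int_{\cU_x(u,t)}f(y)^2\dd y\,.
\end{equation}
The constant in the last term does not depend on $\delta$.

\medskip
\noindent\textbf{Step 1. From any state to a cluster.} For almost every $x$, take an adapted tree on $Z\cup x$. By Lemma~\ref{lem:nodes} with $\delta=1/2$, some vertex has mass at least $c$. By Lemma~\ref{lem:kernel} and \eqref{eq:volume}, $K(x,\cC)\ge c$. Thus \eqref{eq:jump} gives
\begin{equation}\label{eq:step1}
\pi(f^2)\le C\big(\pi(\cD)+\pi(f^2\1_\cC)\big)\,.
\end{equation}

\medskip
\noindent\textbf{Step 2. From a cluster to a pinned cluster.} Let $n\ge1$. To each $x\in\cC$ we associate its tree $T=T(i,h,t)$, and we apply the free case of Lemma~\ref{lem:alternative}. Let $E_a$ be the set of the $x\in\cC$ for which (a) holds, and $E_b=\cC\setminus E_a$.

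We have $o_0=(z_i,0)$ and $o=(z_i,h)$, and the sets $\cU_x(z_i,\cdot)$ are contained in $\cP$. Hence $K(x,\cP)\ge c\delta_n^k$ on $E_a$, and \eqref{eq:jump} applies with $E=E_a$ and $E'=\cP$.

For $x\in E_b$, we use \eqref{eq:climb} at the vertex $(x_1,t-n)$. If $y\in\cU_x(x_1,t-n)$, then $T^{(n)}$ is adapted to $Z\cup y$ by \eqref{eq:attached}, with a constant which does not depend on $n$. So \eqref{eq:omega} and (b) give
\begin{equation}\label{eq:compare}
\pi(x)\,e^{dk(t-n)}\le Ce^{n\psi_0(p)}\,e^{dkt}\,\pi(y)\,.
\end{equation}
Fix $y\in\cC$. It determines $t$, since $y\in\cC_{t-n}$. The $x\in\cC_t$ such that $y\in\cU_x(x_1,t-n)$ satisfy $|x_1-y_1|\le e^{n-t}$ and $|x_a-x_1|\le2e^{-t}$, so their volume is at most $Ce^{dn}e^{-dkt}$. Integrating \eqref{eq:climb} over $E_b$, using Fubini's theorem and adding the contribution of $E_a$, we obtain
\[\pi(f^2\1_\cC)\le C\delta_n^{-k}\big(\pi(\cD)+\pi(f^2\1_\cP)\big)+Ce^{n(\psi_0(p)+d)}\,\pi(f^2\1_\cC)\,.\]
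If $p<Q/\gamma$, then $E_b$ is empty and the last term is absent. Otherwise $\psi_0(p)+d<0$ by \eqref{eq:signs}, and we fix $n$ so that the factor in the last term is at most $1/2$. In both situations,
\begin{equation}\label{eq:step2}
\pi(f^2\1_\cC)\le C\big(\pi(\cD)+\pi(f^2\1_\cP)\big)\,.
\end{equation}

\medskip
\noindent\textbf{Step 3. From a pinned cluster to the unit scale.} Let again $n\ge1$ be arbitrary. To $x\in\cP$ we associate $T=T(i,t,t)$, where $x\in\cP_{i,t}$ and $i$ is the smallest such index. We apply the pinned case of Lemma~\ref{lem:alternative}, in which $o=o_0$.

If (a) holds, then $K(x,y)\ge c\delta_n^k$ on $\cU_x(z_i,0)$, which fills three quarters of $\cC_0$. By the choice of the median, $f(x)f(y)\le0$ for $y$ in at least half of $\cC_0$. Both properties thus hold on a quarter of $\cC_0$, and therefore $f(x)^2\le C\delta_n^{-k}\cD(x)$.

Otherwise (b) holds, and we use \eqref{eq:climb} at the vertex $(z_i,t-n)$. Here $\cU_x(z_i,t-n)\subset\cP_{i,t-n}$, and \eqref{eq:compare} holds with $\psi_{\alpha_i}$ instead of $\psi_0$. The volume of $\cP_{i,t}$ is at most $Ce^{-dkt}$. As in Step 2, we get
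\[\pi(f^2\1_\cP)\le C\delta_n^{-k}\pi(\cD)+C\sum_{i\,:\,p\ge(Q-\alpha_i)/\gamma}e^{n\psi_{\alpha_i}(p)}\,\pi(f^2\1_\cP)\,.\]
All the exponents in this sum are negative by \eqref{eq:signs}. Taking $n$ large gives $\pi(f^2\1_\cP)\le C\pi(\cD)$. With \eqref{eq:step1} and \eqref{eq:step2}, this proves Theorem~\ref{thm:chain}, and hence Theorem~\ref{thm:main}.\qed

\subsection{Proof of the negative result}\label{sec:proofnoLSI}

\begin{proof}[Proof of Proposition~\ref{prop:noLSI}]
Take $k\ge2$ with $s+k>0$ and $k\gamma+\alpha_1>Q$. We claim that, in the trees $T(1,t,t)$, the mass $m(o_t)$ is bounded below uniformly in $t$. If not, it vanishes along a sequence $t\to\infty$. As in \eqref{eq:tight}, for every $\delta>0$ the mass within distance $R_\delta$ of the root is then eventually at least $1-2\delta$, and $\liminf m(o_0)>0$. By \eqref{eq:slope}, $\E_T\eta_{o_j}\ge k\gamma+\alpha_1-Q-2\gamma\sigma\delta$ for $R_\delta<j\le t$. For $\delta$ small, this gives $\E_T(H_{o_0}-H_{o_t})\le-\theta t$ eventually, for some $\theta>0$. Hence $m(o_0)\to0$ by \eqref{eq:decay}, a contradiction.

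By Lemma~\ref{lem:kernel}, it follows that $K(x,\cP_{1,t})\ge c$ for all $t$ and all $x\in\cP_{1,t}$. The numbers $q_t=\pi(\cP_{1,t})$ are positive, and they tend to $0$ because these sets are disjoint.

For $f\in L^2(\pi)$, set $F_f(A)=A^{\otimes k}(f)$. The map $f\mapsto F_f$ is a contraction from $L^2(\pi)$ to $L^2(\nu_s)$. For $f=\1_{\cP_{1,t}}$,
\[\nu_s(|F_f|)=q_t\,,\qquad\nu_s(F_f^2)=\PP(x\in\cP_{1,t},\ y\in\cP_{1,t})\ge cq_t\,.\]
If $f$ is a finite sum of tensor products of smooth functions, then $F_f$ is a cylinder function, and $\cE_s(F_f)\le k^2\pi(f^2)$ by Jensen's inequality. Such functions are dense in $L^2(\pi)$. Approximating $\1_{\cP_{1,t}}$, we obtain cylinder functions $F$ with $\nu_s(|F|)\le2q_t$, $\nu_s(F^2)\ge cq_t/2$ and $\cE_s(F)\le2k^2q_t$. Normalizing them in $L^2(\nu_s)$ gives the first statement. The second one follows, since $\mathrm{Ent}_{\nu_s}(F^2)\ge-2\ln\nu_s(|F|)$ when $\nu_s(F^2)=1$.
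\end{proof}

\section{Conclusion}\label{sec:conclusion}

The normalized stochastic Ricci flow has a spectral gap on the whole range of parameters where its equilibrium exists. The following questions are not answered by our arguments.
\begin{enumerate}
\item What is the value of $\gap_s$? For $s<0$ our constant is not explicit. In particular, how does it behave as $s$ decreases to $-p_*$?
\item Corollary~\ref{cor:flow} is a statement in $L^2$. Does the flow converge exponentially fast in total variation from a given smooth metric? This would require a quantitative smoothing estimate for the semi-group.
\item Does Theorem~\ref{thm:main} hold at the critical value $\gamma=2$? There $Q=\gamma$, so the rays attached to the sampled points have no drift and the tree model has to be modified.
\end{enumerate}

\end{document}
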